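# Analog Codes on Metric Spaces: The Least Dimension in Assouad's Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the problem of embedding a doubling metric space $(X,d)$ in $\mathbb R^n$ so that Euclidean distances are comparable to $d^\alpha$, where $0<\alpha<1$. Assouad's theorem says that some $n$ will do. We give a multilevel construction which works whenever $n>(\dim_A X)/\alpha$ and $n\geqslant 2\dim_N X+1$, where $\dim_A$ and $\dim_N$ are the Assouad and Nagata dimensions. The first condition is necessary for every space, and the second cannot be weakened in general. In particular, for $\alpha\leqslant 1/2$ the least possible $n$ is $\lfloor(\dim_A X)/\alpha\rfloor+1$ for every doubling space.

## I. Introduction

We study how many real coordinates are needed to represent a metric space at all scales at once. For $0<\alpha<1$, call $f:X\to\mathbb R^n$ an *$\alpha$-embedding* with *distortion* $D$ if, for some $a>0$,

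$$a\,d(x,y)^\alpha\leqslant|f(x)-f(y)|\leqslant Da\,d(x,y)^\alpha\qquad(x,y\in X).\tag{1}$$

Such a map is an analog code for the source space $X$. The upper bound makes the encoder continuous. The lower bound ensures that noise of size $\delta$ causes a decoding error $O(\delta^{1/\alpha})$, whatever $\delta$ is. The dimension $n$ plays the part of bandwidth.

In [Ass83], Assouad proved that an $\alpha$-embedding into some $\mathbb R^n$ exists exactly when $X$ is *doubling*, that is, when every ball is covered by a fixed number $\kappa$ of balls of half the radius. He also treated the interval, for which curves of von Koch type show that any $n>1/\alpha$ suffices. Luukkainen and Movahedi-Lankarani [LM94] and Luosto [Luo96] found the least dimension for ultrametric spaces. David and Toro [DT99] embedded $\mathbb R^k$ in $\mathbb R^{k+1}$ for $\alpha$ close to 1. For general spaces, Gupta, Krauthgamer and Lee [GKL03] and Abraham, Bartal and Neiman [ABN08] reduced the dimension to nearly linear, and then linear, in $\log\kappa$. Naor and Neiman [NN12] obtained $O(\log\kappa)$ uniformly for $1/2<\alpha<1$, and David and Snipes [DS13] gave a deterministic proof that $n$ can be taken independent of $\alpha$ in that range.

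These general results identify the dimension at best up to a constant factor. In this paper we determine it exactly. For $\alpha\leqslant1/2$ we find the least $n$ for each individual space. For every $\alpha$ we find the least $n$ that serves all spaces of given Assouad and Nagata dimensions. We know of no earlier determination of either quantity.

The plan comes from the analog codes of Santhi and Vardy [SV06]. They group the binary digits of a source into blocks of $B$ planes, protect each block by a component code of rate $R$, and add infinitely many coded levels with geometric weights. The error then falls as the $B$-th power of the noise at bandwidth expansion $B/R$, so the only waste is the redundancy of the component code. Geometric superposition is also the basis of Assouad's proof. What we take from [SV06] is the use of component codes of rate close to one.

The encoder of [SV06] is discontinuous and relies on digit expansions. Our task is therefore to build *continuous* component codes of rate close to one on an arbitrary doubling space. We first find a map with few collisions and then remove them by a perturbation. This two-step scheme is due to Gromov and Guth [GG12], who used it for thick embeddings of simplicial complexes. The collisions are counted by the moment method for local times of Gaussian fields [Pit78]. As in [GKL03, ABN08, NN12], the Lovász local lemma makes the local choices compatible.

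Section II gives the lower bounds and Section III the construction. Section IV proves that they meet. Examples and comparisons follow in Sections V and VI.

## II. Theoretical Bounds from Dimension Theory

Throughout, $X$ is a nonempty metric space. A set is *$r$-separated* if its points are at mutual distance at least $r$. The *Assouad dimension* $\dim_A X$ is the infimum of those $s$ for which there is a constant $K$ with the following property:

$$\text{an $r$-separated subset of a ball of radius $r'\geqslant r$ has at most } K(r'/r)^s\text{ points.}\tag{2}$$

It is finite exactly when $X$ is doubling, and $\dim_A X\leqslant\log_2\kappa$.

The *Nagata dimension* $\dim_N X$ is the least integer $N$ for which there is a constant $c$ with the following property [LS05]. For every $r>0$, the space has a cover by sets of diameter at most $cr$, such that each subset of diameter at most $r$ meets at most $N+1$ of them. Le Donne and Rajala [LR15] proved that every metric space satisfies

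$$\dim_N X\leqslant\dim_A X.\tag{3}$$

The first lower bound counts volume. If $X$ has an $\alpha$-embedding in $\mathbb R^n$, then

$$\dim_A X<\alpha n.\tag{4}$$

This follows from a standard porosity argument (compare [Luu98]), which we recall. Let $f$ satisfy (1), and put $E=f(X)$. Since $\alpha<1$, there is an integer $k\geqslant3$ with

$$(k-2)^{1/\alpha}>(k-1)(2\sqrt n\,D)^{1/\alpha}.$$

Divide any cube of side $r$ into $k^n$ equal subcubes, and suppose that $E$ meets all of them. Choose points $f(x_1),\dots,f(x_k)$ in the successive subcubes of one row. Consecutive points are within $2\sqrt n\,r/k$, and the first and last are at least $(k-2)r/k$ apart. By (1), the triangle inequality for $x_1,\dots,x_k$ contradicts the choice of $k$.

Hence $E$ misses a subcube of every cube. By iteration, the part of $E$ in a cube of side $r$ is covered by $(k^n-1)^j$ cubes of side $rk^{-j}$, so $\dim_A E<n$. Finally, (1) gives $\dim_A E=(\dim_A X)/\alpha$, which proves (4).

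The second lower bound is topological. By the van Kampen–Flores theorem [Mat03, Theorem 5.1.1], for $N\geqslant1$ the $N$-skeleton of the $(2N+2)$-dimensional simplex has no continuous injection into $\mathbb R^{2N}$. With its Euclidean metric, this polyhedron has Assouad dimension $N$. By (3), its Nagata dimension is at most $N$.

## III. Construction of the Embeddings

Let $N=\dim_N X$, and assume $n\geqslant2N+1$ and $\dim_A X<\alpha n$. Fix $s$ and $\beta$ with

$$\dim_A X<s<\beta n,\qquad\beta<\alpha,$$

and let $K$ and $c$ be the constants of Section II. Put $\rho=c+1$, and let $\mathbb B$ be the closed unit ball of $\mathbb R^n$. The constants $A,C,C_0,C_1,\dots$ below depend only on $n,s,\beta,N,K,c$. In particular, they are unchanged when the metric is rescaled. The value of $C$ may vary from line to line.

A *component code* has a block length $L$, with $\lambda=2^L\geqslant3\rho$. It takes a 1-Lipschitz map $g:X\to\mathbb R^n$, which represents the levels already encoded, and modifies it in two steps.

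**Spreading.** For $q=0,\dots,L$, choose a maximal $2^q$-separated set $P_q\subset X$. For $p\in P_q$, define

$$\varphi_{q,p}(x)=\min\{1,\ (2-2^{-q}d(x,p))^+\}.$$

This function is $2^{-q}$-Lipschitz. It equals 1 when $d(x,p)\leqslant2^q$ and vanishes when $d(x,p)\geqslant2^{q+1}$. Given *labels* $v_{q,p}\in\mathbb B$, set

$$G(x)=g(x)+\sum_{q=0}^{L}2^{\beta q}\sum_{p\in P_q}\varphi_{q,p}(x)\,v_{q,p}.\tag{5}$$

A ball of radius $\lambda$ has at most about $\lambda^s$ distinguishable points, and (5) spreads them over about $\lambda^{\beta n}$ unit cells. The rate of the component code is thus $s/(\beta n)$, which may be arbitrarily close to one.

**Separating.** Take a Nagata cover $\{U_i\}$ for $r=1$, with nonempty members, and pick $x_i\in U_i$. Define

$$\theta_i(x)=(1-2\operatorname{dist}(x,U_i))^+,\qquad\psi_i=\frac{\theta_i}{\sum_{i'}\theta_{i'}},\qquad\sigma(x)=\{i:\psi_i(x)>0\}.$$

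Given further labels $u_i\in\mathbb B$, the output of the component code is

$$h(x)=\sum_i\psi_i(x)\,z_i,\qquad z_i=G(x_i)+u_i.\tag{6}$$

The labels will be chosen in Lemmas IV.2 and IV.3.

**Superposition.** Put $\Lambda=\lambda/(3\rho)$. For $j\in\mathbb Z$, let

$$r_j=\Lambda^{-j},\qquad w_j=r_j^\alpha.$$

Start with $f_J=0$ for some integer $J$. For $j>J$, apply the component code to the space $(X,d/r_j)$ with input $g=f_{j-1}/w_j$, and put $f_j=w_jh$. Thus level $j$ is added with the geometric weight $w_j$. The embedding will be obtained from $\lim_j f_j$.

## IV. The main results

The first lemma lists the properties of a component code that do not depend on its labels.

**Lemma IV.1** *There are constants $C_0,C_1,A$ such that, for every $L$, every 1-Lipschitz $g$ and all labels:*

*(i) $G$ is $C_0$-Lipschitz and $|G-g|\leqslant C_0\lambda^\beta$.*

*(ii) A ball of radius $r\geqslant1$ contains $x_i$ for at most $Cr^s$ indices $i$.*

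*(iii) $|\sigma(x)|\leqslant N+1$. If $i\in\sigma(x)$, then $d(x,x_i)\leqslant\rho$ and $|z_i-G(x)|\leqslant C_1$. Consequently $|h-G|\leqslant C_1$.*

*(iv) $h$ is $A$-Lipschitz and $|h-g|\leqslant A\lambda^\beta$.*

*Proof.*

(i) By (2), for each $q$ at most $K2^s$ of the functions $\varphi_{q,p}$ are nonzero at a given point. Hence $|G-g|\leqslant K2^s\sum_{q\leqslant L}2^{\beta q}$. The Lipschitz constant of $G$ is at most $1+2K2^s\sum_{q\geqslant0}2^{(\beta-1)q}$, which is finite.

(ii) By (2), the ball is covered by at most $K(2r)^s$ sets of diameter at most 1. Each of these meets at most $N+1$ members of the cover.

(iii) If $i\in\sigma(x)$, then $U_i$ meets the open ball of radius $1/2$ about $x$. This gives the bounds on $|\sigma(x)|$ and $d(x,x_i)$. By (i), we may take $C_1=C_0\rho+1$. The point $h(x)$ is a convex combination of the $z_i$ with $i\in\sigma(x)$.

(iv) The second claim follows from (i) and (iii). Each $\theta_i$ is 2-Lipschitz and $\sum_i\theta_i\geqslant1$. Therefore

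$$\sum_i|\psi_i(x)-\psi_i(y)|\leqslant8(N+1)\,d(x,y).$$

If $d(x,y)\leqslant1$, write

$$h(x)-h(y)=\sum_i\big(\psi_i(x)-\psi_i(y)\big)\big(z_i-G(x)\big).$$

In every nonzero term $|z_i-G(x)|\leqslant C_0+C_1$, which gives the Lipschitz bound. If $d(x,y)>1$, then $|h(x)-h(y)|\leqslant C_0d(x,y)+2C_1\leqslant(C_0+2C_1)d(x,y)$. ∎

We use the local lemma in the following form. Let countably many labels be independent and uniform on $\mathbb B$. Consider a family of open *bad events*, each determined by finitely many labels. Suppose that each has probability at most $\pi$ and shares labels with at most $\Delta$ others. If $e\pi(\Delta+1)\leqslant1$, then some choice of labels avoids all the bad events. For finite families this is [AS16, Corollary 5.1.2]. The general case follows because a product of copies of $\mathbb B$ is compact.

Put $M=4C_1+2$, and define the *collision list* of an index $i$ by

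$$\Gamma(i)=\{i':\ d(x_i,x_{i'})\leqslant2\lambda,\ \ |G(x_i)-G(x_{i'})|<M\}.$$

The next lemma says that any rate below one permits lists of length only logarithmic in $\lambda$.

**Lemma IV.2** *There is an integer constant $C_2$ such that the labels $v_{q,p}$ can be chosen with $|\Gamma(i)|\leqslant C_2L$ for every $i$.*

*Proof.*

Choose the labels independently and uniformly. Fix $i$ and put $y_0=x_i$. Consider indices $i_1,\dots,i_k$, with repetitions allowed, whose points $y_t=x_{i_t}$ lie within $2\lambda$ of $y_0$. Define

$$E_t=\{|G(y_t)-G(y_0)|<M\},\qquad d_t=\min_{0\leqslant t'<t}d(y_t,y_{t'}).$$

We claim that

$$\Pr(E_1\cap\dots\cap E_t)\leqslant C(1+d_t)^{-\beta n}\Pr(E_1\cap\dots\cap E_{t-1}).\tag{7}$$

For $d_t<4$ this holds if $C$ is large enough. Otherwise choose $q$ with $4\cdot2^q\leqslant d_t<8\cdot2^q$. Since $d_t\leqslant2\lambda$, we have $0\leqslant q\leqslant L$. By maximality of $P_q$, some $p\in P_q$ lies within $2^q$ of $y_t$. It is at distance at least $3\cdot2^q$ from $y_0,\dots,y_{t-1}$. Thus $\varphi_{q,p}$ equals 1 at $y_t$ and vanishes at all the earlier points.

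Condition on every label except $v_{q,p}$. This determines $E_1,\dots,E_{t-1}$, while $E_t$ confines $v_{q,p}$ to a ball of radius $M2^{-\beta q}$. The conditional probability of $E_t$ is at most $(M2^{-\beta q})^n$, and (7) follows.

Since $s<\beta n$, Lemma IV.1(ii) and a summation over dyadic shells give

$$\sum_{i'}(1+d(x_{i'},y))^{-\beta n}\leqslant C\qquad\text{for every }y\in X.$$

Hence, for fixed $y_0,\dots,y_{t-1}$, the sum of $(1+d_t)^{-\beta n}$ over $i_t$ is at most $Ct$. Apply (7) for each $t$, and sum over $i_k,\dots,i_1$ in that order. This yields

$$\mathbb E\,|\Gamma(i)|^k\leqslant C_3^{\,k}\,k!\qquad(k\geqslant1).$$

It follows that $\mathbb E\exp(|\Gamma(i)|/(2C_3))\leqslant2$, and therefore

$$\Pr(|\Gamma(i)|>C_2L)\leqslant2\exp(-C_2L/(2C_3)).$$

The bad event $\{|\Gamma(i)|>C_2L\}$ is open. It involves only the finitely many labels $v_{q,p}$ with $d(p,x_i)<4\lambda$. Two such events can share a label only if $d(x_i,x_{i'})<8\lambda$. By Lemma IV.1(ii), we may take $\Delta=C2^{sL}$. The local lemma applies once $C_2$ is a sufficiently large constant. ∎

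Short lists can now be resolved at a cost which is only polynomial in $L$. This is where we use $n\geqslant2N+1$.

**Lemma IV.3** *Fix labels $v_{q,p}$ as in Lemma IV.2. There is a constant $C_4\geqslant1$ such that the labels $u_i$ can be chosen with*

$$|h(x)-h(y)|\geqslant\varepsilon:=\frac1{C_4L^{2N+2}}\qquad\text{whenever }3\rho\leqslant d(x,y)\leqslant\lambda.$$

*Proof.*

Let $3\rho\leqslant d(x,y)\leqslant\lambda$. If $|G(x)-G(y)|>2C_1+1$, then $|h(x)-h(y)|>1$ by Lemma IV.1(iii), whatever the labels are. Otherwise, call the pair of index sets $(\sigma,\tau)=(\sigma(x),\sigma(y))$ *critical*. The family of critical pairs does not depend on the $u_i$.

The two sets of a critical pair are disjoint, because a common index would give $d(x,y)\leqslant2\rho$. Moreover, any $i,i'\in\sigma\cup\tau$ satisfy

$$d(x_i,x_{i'})\leqslant\lambda+2\rho\leqslant2\lambda,\qquad|G(x_i)-G(x_{i'})|\leqslant2C_0\rho+2C_1+1<M.$$

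So $\sigma\cup\tau\subset\Gamma(i)$ for every $i\in\sigma\cup\tau$. Both sets have at most $N+1$ elements. Each index therefore occurs in at most $(C_2L)^{2N+2}$ critical pairs.

Let $T_\sigma$ be the convex hull of $\{z_i:i\in\sigma\}$. Then $h(x)\in T_{\sigma(x)}$. It suffices to avoid, for every critical pair, the open bad event

$$\operatorname{dist}(T_\sigma,T_\tau)<\varepsilon.$$

Choose the $u_i$ independently and uniformly. For probability vectors $\xi$ on $\sigma$ and $\eta$ on $\tau$, put

$$Z(\xi,\eta)=\sum_{i\in\sigma}\xi_iz_i-\sum_{i\in\tau}\eta_iz_i.$$

Both hulls have diameter at most $2C_1$. Hence $Z$ is $2C_1$-Lipschitz in each argument for the $\ell_1$ norm. Each argument ranges over a simplex of dimension at most $N$, which has an $\varepsilon$-net of at most $C\varepsilon^{-N}$ points. On the bad event, some pair of net points satisfies $|Z|<(1+4C_1)\varepsilon$.

For a fixed pair of net points, some $i\in\sigma$ has $\xi_i\geqslant1/(N+1)$, and this index is not in $\tau$. Conditioning on all labels other than $u_i$ gives

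$$\Pr\big(|Z|<(1+4C_1)\varepsilon\big)\leqslant\big((N+1)(1+4C_1)\varepsilon\big)^n.$$

The bad event therefore has probability at most $C\varepsilon^{n-2N}\leqslant C\varepsilon$. It shares labels with at most $(2N+2)(C_2L)^{2N+2}$ others. The local lemma applies once $C_4$ is a sufficiently large constant. ∎

The component code moves points by at most $A\lambda^\beta$ and creates a separation $\varepsilon$. The weights of successive levels differ by a factor of order $\lambda^\alpha$. Since $\beta<\alpha$, the later levels cannot undo the work of an earlier one when the block is long.

**Theorem IV.1** *Let $0<\alpha<1$ and $n\geqslant2\dim_N X+1$. Then $X$ has an $\alpha$-embedding in $\mathbb R^n$ if and only if $\dim_A X<\alpha n$. For $\alpha\leqslant1/2$, the equivalence holds for all $n\geqslant1$, with no hypothesis on $\dim_N X$.*

*Proof.*

Necessity is (4). If $\alpha\leqslant1/2$ and $\dim_A X<\alpha n$, then (3) gives $2\dim_N X<n$. So the last sentence follows from the first.

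For sufficiency we use the construction of Section III. Since $\beta<\alpha<1$ and $1/\varepsilon$ is polynomial in $L$, we can fix $L$ so large that

$$\Lambda^{1-\alpha}\geqslant A,\qquad\Lambda^\alpha\geqslant2,\qquad A\lambda^\beta\Lambda^{-\alpha}\leqslant\varepsilon/8.\tag{8}$$

Suppose that $f_{j-1}$ is $(w_j/r_j)$-Lipschitz, as $f_J=0$ is. Then $f_{j-1}/w_j$ is 1-Lipschitz on $(X,d/r_j)$, and the three lemmas apply. Together with (8), they give

$$\operatorname{Lip}f_j\leqslant Aw_j/r_j\leqslant w_{j+1}/r_{j+1},\tag{9}$$

$$|f_j-f_{j-1}|\leqslant A\lambda^\beta w_j\leqslant\varepsilon w_{j-1}/8,\tag{10}$$

$$|f_j(x)-f_j(y)|\geqslant\varepsilon w_j\quad\text{if }3\rho r_j\leqslant d(x,y)\leqslant\lambda r_j.\tag{11}$$

By (9), the induction continues. By (10) and $\Lambda^\alpha\geqslant2$, the maps $f_j$ converge uniformly to a map $f$ with

$$|f-f_j|\leqslant\varepsilon w_j/4.$$

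Since $\lambda r_j=3\rho r_{j-1}$, the ranges in (11), for $j>J$, cover all distances in $(0,3\rho r_J]$. Let $d(x,y)$ lie in the $j$-th range, so that $r_j\leqslant d(x,y)\leqslant\lambda r_j$. From (11) we obtain

$$|f(x)-f(y)|\geqslant\frac{\varepsilon w_j}{2}\geqslant\frac{\varepsilon}{2\lambda^\alpha}\,d(x,y)^\alpha.$$

From (9) we obtain

$$|f(x)-f(y)|\leqslant A\lambda w_j+\frac{\varepsilon w_j}{2}\leqslant(A\lambda+1)\,d(x,y)^\alpha.$$

If $X$ is bounded, choose $J$ with $3\rho r_J\geqslant\operatorname{diam}X$, and the proof is complete.

If $X$ is unbounded, translate each map so that it vanishes at a fixed base point, and let $J\to-\infty$. The two constants above do not depend on $J$, and $X$ is separable by (2). The Arzelà–Ascoli diagonal argument gives a pointwise convergent subsequence. Its limit satisfies both inequalities for all $x,y$. ∎

**Theorem IV.2** *Let $0<\alpha<1$ and $s>0$, and let $N$ be an integer with $0\leqslant N\leqslant s$. The least $n$ such that every metric space with $\dim_A X\leqslant s$ and $\dim_N X\leqslant N$ has an $\alpha$-embedding in $\mathbb R^n$ is*

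$$\max\{\lfloor s/\alpha\rfloor+1,\ 2N+1\}.$$

*If only $\dim_A X\leqslant s$ is assumed, the least $n$ is $\max\{\lfloor s/\alpha\rfloor+1,\ 2\lfloor s\rfloor+1\}$.*

*Proof.*

The first value suffices by Theorem IV.1. To see that it is necessary, give $\{0,1\}^{\mathbb N}$ the ultrametric $2^{-k/s}$, where $k$ is the first position of disagreement. This space has Assouad dimension $s$ and Nagata dimension 0. By (4), it requires $n>s/\alpha$. For $N\geqslant1$, the van Kampen–Flores polyhedron requires $n\geqslant2N+1$. The second statement is the case $N=\lfloor s\rfloor$, by (3). ∎

## V. Discussion and Examples

### A. *Euclidean Spaces and the Heisenberg Group*

For $\alpha\leqslant1/2$, the least dimension for $\mathbb R^k$ is $\lfloor k/\alpha\rfloor+1$. Applying Assouad's curves to each coordinate uses $k(\lfloor1/\alpha\rfloor+1)$ dimensions. At $\alpha=1/2$, joint encoding therefore reduces $3k$ to the optimal $2k+1$.

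The three-dimensional Heisenberg group with its Carnot–Carathéodory metric has Assouad dimension 4. Its least dimension is $\lfloor4/\alpha\rfloor+1$ for $\alpha\leqslant1/2$. Nine dimensions suffice for every $\alpha\in[1/2,1)$.

### B. *Quasisymmetric Embeddings*

Let $Q$ be the conformal Assouad dimension of $X$, the infimum of $\dim_A Y$ over spaces $Y$ quasisymmetrically equivalent to $X$. A quasisymmetric embedding in $\mathbb R^n$ requires $n\geqslant Q$. Conversely, one exists whenever

$$n>Q\qquad\text{and}\qquad n\geqslant2\dim_N X+1.$$

Indeed, choose such a $Y$ and an $\alpha<1$ with $\dim_A Y<\alpha n$. Nagata dimension is a quasisymmetric invariant [LS05, Theorem 1.2], so Theorem IV.1 applies to $Y$. Every $\alpha$-embedding is quasisymmetric. In particular, if $Q$ is not an integer and $Q>2\dim_N X$, the least quasisymmetric embedding dimension is $\lceil Q\rceil$.

### C. *Continuous Analog Codes*

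Take $X=[0,1]^k$ and $\alpha=1/B$, with $B\geqslant2$ an integer. Theorem IV.1 gives an encoder $f$ of length $n=kB+1$, which we scale to meet a unit power constraint. If the noise vector is $Z$, a nearest-point decoder satisfies $|f(\hat x)-f(x)|\leqslant2|Z|$. By (1),

$$|\hat x-x|\leqslant(2|Z|/a)^B.$$

On a Gaussian channel of signal-to-noise ratio $\gamma$, the mean squared error is thus at most a constant times $\gamma^{-B}$, for every $\gamma$. The constant depends on $k$ and $B$. This is the decay law of [SV06], obtained at bandwidth expansion $B+1/k$ with a Hölder continuous encoder of finite length.

## VI. Comparison with Prior Bounds on Dimension

The general bound of [NN12] is $O(\log\kappa)$ for $1/2<\alpha<1$. Theorem IV.1 gives $\lfloor2\dim_A X\rfloor+1$ throughout this range, which is at most $2\log_2\kappa+1$. By Theorem IV.2, this cannot be improved when $\dim_A X$ is a positive integer. For $\alpha\leqslant1/2$, Theorem IV.1 extends the criterion of [LM94, Luo96] from ultrametrics to all metrics of the form $d^\alpha$: such a metric embeds bi-Lipschitzly in $\mathbb R^n$ exactly when its Assouad dimension is less than $n$.

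Gromov and Guth [GG12] embed an $N$-dimensional complex of bounded degree with $V$ vertices, with unit thickness, in a ball of radius $V^{1/(n-N)+o(1)}$ in $\mathbb R^n$, for $n\geqslant2N+1$. For a block with $V=\lambda^s$, this radius is below $\lambda^\alpha$ only when $n>s/\alpha+N$. The multilevel spreading (5) keeps the image of every unit ball bounded, and this removes the additive term $N$.

Two questions are not settled here. First, we have not optimized the distortion. The condition $\Lambda^{1-\alpha}\geqslant A$ makes our bound exponential in $1/(1-\alpha)$, whereas the bound of [NN12] is polynomial. Second, for $\alpha>1/2$ a particular space may embed in dimension $n\leqslant2\dim_N X$, as the examples of [DT99] show. Topological obstructions matter in that range, and Theorem IV.1 does not say which individual spaces embed there.

## VII. Summary

We built continuous component codes of rate close to one on doubling spaces and superposed them with geometric weights. The result is an $\alpha$-embedding in $\mathbb R^n$ whenever $n>(\dim_A X)/\alpha$ and $n\geqslant2\dim_N X+1$. This gives the least dimension in Assouad's theorem for every space when $\alpha\leqslant1/2$, and the least worst-case dimension for every $\alpha$.
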